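\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newcommand{\Knc}{K^{-\infty}}
\newcommand{\Gnc}{G^{-\infty}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\rprod}{{\textstyle\prod'}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem*{ThmPlain}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
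\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}

\title[The Novikov conjecture in $G$-theory]
{The Novikov conjecture in controlled algebraic $G$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves that the assembly map in the $G$-theory of Carlsson and Goldfarb is a split injection for every Noetherian ring and every finitely generated group with a finite dimensional classifying space. No condition is imposed on the large scale geometry of the group. We also show that the Cartan map from $K$-theory to this $G$-theory is an equivalence for all finitely generated torsion-free groups and all regular Noetherian rings.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The group ring $R[\Gamma]$ of an infinite group is seldom Noetherian, so its $G$-theory depends on a choice of modules. Carlsson and Goldfarb \cite{CG11} made a geometric choice. A finite generating set $\Sigma$ of a module $F$ gives a filtration $F(S)=\langle S\Sigma\rangle_R$ by the subsets $S$ of $\Gamma$. They single out the exact category $\B(R[\Gamma])$ of modules which have a \textit{strict} filtration of this kind and write $\Gnc(R[\Gamma])$ for its nonconnective $K$-theory. For a Noetherian ring $R$, induction of modules gives the assembly map
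\[
A_G\colon B\Gamma_+\wedge \Gnc(R)\longrightarrow \Gnc(R[\Gamma]).
\]
The \textit{integral Novikov conjecture in $G$-theory} says that $A_G$ is a split injection when $\Gamma$ is torsion-free. It is proved in \cite{CG11} for groups which have both a finite classifying space and finite asymptotic dimension.

The goal of this paper is to weaken the first hypothesis and remove the second.

\begin{ThmPlain}[Novikov conjecture in $G$-theory, Theorem \ref{T:Main}]
Let $\Gamma$ be a finitely generated group with a finite dimensional classifying space. Then $A_G$ is a split injection of spectra for every left Noetherian ring $R$.
\end{ThmPlain}

The splitting survives when the target is enlarged to the $K$-theory of all modules of type $\FP_\infty$ (Corollary \ref{C:FP}). Here $\FP_\infty$ cannot be replaced by $\FP_k$ for any finite $k$ (Remark \ref{R:Sharp}).

The closest earlier results all restrict the coarse geometry of $\Gamma$. In $K$-theory, finite asymptotic dimension \cite{CG04} was relaxed to finite decomposition complexity by Ramras--Tessera--Yu \cite{RTY}. Kasprowski \cite{Kas} allowed finite dimensional classifying spaces, and \cite{BEKW,BCKW} allowed coefficients in stable $\infty$-categories. These results pass to $G$-theory when the Cartan map is an equivalence. For regular rings of finite global dimension, the necessary resolutions were constructed under finite asymptotic dimension \cite{CG16} or straight finite decomposition complexity \cite{Gol,GG}, together with a homological finiteness condition on $\Gamma$. For such rings and the groups of \cite{CG11}, the preprint \cite{CG13} also asserts that assembly is surjective.

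The proof has an algebraic half and a geometric half. In section 2 we show that a strict filtration is determined by its values on sets of bounded diameter. This produces finite resolutions over any torsion-free group.

\begin{ThmPlain}[Comparison, Theorem \ref{T:Comp}]
For every finitely generated torsion-free group $\Gamma$, the map $A_G$ is equivalent to the $K$-theoretic assembly map with coefficients in the bounded derived category of finitely generated $R$-modules. If $R$ is regular, the Cartan map $\Knc(R[\Gamma])\to\Gnc(R[\Gamma])$ is an equivalence.
\end{ThmPlain}

In section 3 we replace $\Gamma$ by a space of paths in $\Gamma$, with the flow given by translation in time. We cover this space by two regions with a wide overlap. Each region has a map to a fixed finite dimensional complex which is as nearly invariant under the flow as we wish. The only property of $\Gamma$ used is that its balls grow at most exponentially. In section 4 a transfer to the space of paths, followed by excision, proves a vanishing theorem in bounded $K$-theory. Section 5 obtains the splitting by descent.

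Several of the ideas come from elsewhere. Descent is due to Carlsson \cite{Car}, and the transfer to a flow space to Farrell and Jones \cite{FJ}. Transfers along homotopy actions were introduced by Bartels--L\"uck \cite{BL} and Wegner \cite{Weg}. Our use of sequences of controlled objects follows these papers and \cite{BKW}. Section 3 combines the exponentially shifted distances of Miller--Peng--Xu \cite{MPX} with Maurey's sampling argument. We associate the idea of playing the exponential number of short paths against a superexponential estimate with the preprint \cite{OA} on the Bass conjecture; no result of that preprint is used.

We do not prove the conjecture for torsion-free groups of infinite cohomological dimension, and we do not prove that $A_G$ is surjective. The Comparison Theorem reduces both questions to $K$-theory. For instance, together with \cite[Theorem 1.7]{BKW} it shows that $A_G$ is an equivalence for the finitely generated torsion-free groups in the class treated there, once one uses Quillen's fundamental theorem of $G$-theory for the infinite cyclic subgroups.

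Throughout, $R$ is left Noetherian and $\Gamma$ is finitely generated, with a left invariant word metric $d$. We write $S[r]$ for the $r$-enlargement of a subset and $x[r]$ for a ball. Nonconnective $K$-theory is that of \cite{Sch,BGT}. For an exact category it is the $K$-theory of the bounded derived category.

\section{Strict filtered modules}

In this section $\Gamma$ is torsion-free, so it acts freely on its nonempty finite subsets. An \textit{induced module} is one of the form $R[\Gamma]\otimes_R N$ with $N$ finitely generated.

\begin{Def}[Carlsson--Goldfarb]
The filtration $F(S)=\langle S\Sigma\rangle_R$ is \textit{strict} if there is $\ell\ge0$ such that for all $S,U\subset\Gamma$
\begin{align}
F(S)\cap F(U)&\subset \sum_{x\in U}F(S)\cap F(x[\ell]),\label{E:lean}\\
F(S)\cap F(U)&\subset F(S[\ell]\cap U[\ell]).\label{E:ins}
\end{align}
The category $\B(R[\Gamma])$ consists of the modules which are strict for some finite generating set $\Sigma$.
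\end{Def}

These inclusions say that every $F(S)$ is lean and insular. In \cite{CG11} the constant is an order preserving function of $S$, so it can be replaced by its value at $S=\Gamma$. The exact sequences used there are the short exact sequences whose maps are boundedly bicontrolled. We will see that this last condition is automatic.

Let $P$ be the free module on $\Sigma$ with its evident filtration. Let $K$ be the kernel of $P\to F$, and put $K(S)=K\cap P(S)$. We allow $\Sigma$ to be a family with repetitions.

\begin{Lem}\label{L:Strict}
The following are equivalent.
\begin{enumerate}
\item[(a)] The filtration of $F$ is strict.
\item[(b)] For some $D$, each $K(S)$ is the sum of the $K(A)$ with $A\subset S$ and $\diam A\le D$.
\item[(c)] For some $D$, one has $F(S)\cap F(U)\subset F(S\cap U[D])$ for all $S$ and $U$.
\end{enumerate}
\end{Lem}

\begin{proof}
Assume (a), and let $v\in F(S)\cap F(\{x\})$. Put $S_0=S\cap x[4\ell]$ and $S_1=S\setminus S_0$. Write $v=a+b$ with $a\in F(S_0)$ and $b\in F(S_1)$. Then $a\in F(S_0)\cap F(\{x\}\cup S_1)$, so \eqref{E:lean} gives $a=a_0+a_1$ with $a_0\in F(S_0)\cap F(x[\ell])$ and $a_1\in F(S_1[\ell])$. By \eqref{E:ins},
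\[
v-a_0=a_1+b\in F(x[\ell])\cap F(S_1[\ell])=0.
\]
Hence $v\in F(S\cap x[4\ell])$.

Now take $k\in K$ with support $S$, and let $x\in S$. The component of $k$ at $x$ maps into $F(S\setminus x)\cap F(\{x\})$. By the previous paragraph, some element of $K(S\cap x[4\ell])$ has the same component at $x$. Subtracting it reduces the support. Induction gives (b) with $D=8\ell$.

Assume (b), and let $p\in P(S)$ and $q\in P(U)$ have the same image in $F$. Decompose $p-q\in K(S\cup U)$ as in (b). Let $k$ be the sum of the terms for which $A$ misses $U$. Then $p-k$ lies in $P(S)\cap P(U[D])$, which gives (c). Finally, (c) implies (a) with $\ell=D$.
\end{proof}

\begin{Def}
A \textit{system} is a $\Gamma$-equivariant functor $M$ from finite subsets of $\Gamma$ to finitely generated $R$-modules with $M(\varnothing)=0$. It is \textit{$D$-local} if
\[
0\to M(S\setminus\{x,y\})\to M(S\setminus x)\oplus M(S\setminus y)\to M(S)\to0
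\]
is exact whenever $x,y\in S$ and $d(x,y)>D$.
\end{Def}

In a $D$-local system, $M(S)$ is generated by the images of the $M(A)$ with $A\subset S$ and $\diam A\le D$. If two terms of a short exact sequence of systems are $D$-local, so is the third. The system $P$ is $0$-local, and $K$ is $D$-local exactly when (b) holds. Therefore \textit{the filtration of $F$ is strict if and only if it is a $D$-local system for some $D$.}

\begin{Prop}\label{P:Res}
\begin{enumerate}
\item $\B(R[\Gamma])$ contains the induced modules and is closed under extensions. All short exact sequences in it are boundedly bicontrolled.
\item Every object has a finite resolution by induced modules.
\item Every object is the quotient of a finitely generated free module by a submodule in $\B(R[\Gamma])$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) An induced module is $0$-local for generators chosen in $N$. Let $0\to F'\to F\to F''\to0$ be exact with strict ends, and lift the generators of $F''$ to $F$. The relations $K''$ of $F''$ then map to $F'$. There are finitely many orbits of sets of diameter at most $D$, so by (b) there is an integer $b$ such that $K''(S)$ maps into $F'(S[b])$ for all $S$.

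Replace the generating set $\Sigma'$ of $F'$ by $1[b]\Sigma'$. The new filtration is $S\mapsto F'(S[b])$, which still satisfies (c). Filter $F$ using these generators and the lifted ones. Then every sequence $0\to F'(S)\to F(S)\to F''(S)\to0$ is exact. So $F$ is strict and both maps are bicontrolled.

(2) For a $D$-local system $M$ put
\[
Q(S)=\bigoplus_{A\subset S,\ \diam A\le D}M(A).
\]
This system is $D$-local, its colimit is an induced module, and it surjects onto $M$. The kernel is again $D$-local. If $M$ vanishes on sets with fewer than $i$ elements, the kernel vanishes on sets with at most $i$ elements. A $D$-local system which vanishes on sets with at most $|1[D]|$ elements is zero. So the process stops, and we pass to colimits.

(3) Choose finitely many $\kappa_j\in K(A_j)$, with $A_j$ nonempty of diameter at most $D$, such that each $K(S)$ is spanned by the $\gamma\kappa_j$ with $\gamma A_j\subset S$. Let $Q$ be free on symbols $q_j$, and let $Q(S)$ be spanned by the $\gamma q_j$ with $\gamma A_j\subset S$. The kernel $K_1$ of $Q\to K$ is a $D$-local system.

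Let $Q'$ be free on symbols $q_{j,a}$, $a\in A_j$, with the filtration given by this generating set. Define
\[
\iota\colon Q\to Q',\qquad \iota(q_j)=\sum_{a\in A_j}a\,q_{j,a}.
\]
This is a split injection with a free cokernel $L$, and $\iota^{-1}Q'(S)=Q(S)$. Thus $\iota K_1\cap Q'(S)=\iota K_1(S)$. By (b), the module $Q'/\iota K_1\cong K\oplus L$ is strict. It is the kernel of $P\oplus L\to F$.
\end{proof}

For a differential graded (dg) category $\cB$ with a $\Gamma$-action, the crossed product $\cB\rtimes\Gamma$ has the same objects as $\cB$ and morphism complexes $\bigoplus_\gamma\cB(M,\gamma N)$. It models the homotopy orbits of $\cB$, and there is a natural assembly map
\[
\alpha(\cB)\colon\Knc(\cB)_{h\Gamma}\longrightarrow\Knc(\cB\rtimes\Gamma).
\]
Let $\cA_R$ be the dg category of bounded below chain complexes of finitely generated projective $R$-modules with bounded homology. We give it the trivial action. Then $\Knc(\cA_R)\simeq\Gnc(R)$.

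\begin{Thm}[Comparison]\label{T:Comp}
Induction gives an equivalence $\Knc(\cA_R\rtimes\Gamma)\simeq\Gnc(R[\Gamma])$ which identifies $\alpha(\cA_R)$ with $A_G$. If $R$ is regular, the Cartan map of $R[\Gamma]$ is an equivalence.
\end{Thm}

\begin{proof}
By parts (1) and (3) of Proposition \ref{P:Res}, Ext groups in $\B(R[\Gamma])$ are computed by free resolutions. So its bounded derived category embeds fully faithfully in the derived category $D(R[\Gamma])$.

Induction $\cA_R\rtimes\Gamma\to D(R[\Gamma])$ is also fully faithful. Indeed,
\[
\bigoplus_\Gamma\Hom_R(M,N)\longrightarrow\Hom_R\Bigl(M,\bigoplus_\Gamma N\Bigr)
\]
is a quasi-isomorphism, since $M$ is degreewise finitely generated projective and $N$ can be replaced by a bounded complex.

By part (2), the two images generate the same thick subcategory. Both assembly maps come from induction and right multiplication by $\Gamma$, so they agree. If $R$ is regular, this thick subcategory consists of the perfect complexes.
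\end{proof}

\section{Control on the space of paths}

Fix $h\ge1$ with $|x[r]|\le e^{hr}$ for all $r\ge0$. The constructions in this section are not $\Gamma$-equivariant.

\begin{Def}
For an integer $n\ge1$, let $\Omega_n$ be the set of right continuous step functions $\omega\colon\RR\to\Gamma$ such that, on each open interval of length $1$, the function $\omega$ has at most $n$ jumps and its image has diameter at most $n$. In particular,
\[
d(\omega(s),\omega(t))\le n(|s-t|+1).
\]
We use the topology of convergence in measure on bounded intervals and the flow $(\sigma_t\omega)(s)=\omega(t+s)$. A function on $\Omega_n$ has \textit{finite range} if it is a continuous function of the restriction of $\omega$ to a fixed bounded interval.
\end{Def}

We first attach slowly varying weights to a small number of points near a path.

\begin{Prop}\label{P:Sparse}
Fix $n$ and $\epsilon>0$. For every sufficiently large integer $m$ there are $r>0$ and functions $\phi_y\colon\Omega_n\to[0,1]$, $y\in\Gamma$, depending continuously on $\omega|[-2m,2m]$, such that
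\begin{enumerate}
\item $|\phi_y(\sigma_t\omega)-\phi_y(\omega)|\le|t|/m$;
\item $\max_y\phi_y(\omega)=1$, and $\phi_y(\omega)=0$ if $d(y,\omega(0))>r$;
\item for each $\omega$, at most $\epsilon m$ points $y$ have $\phi_y(\sigma_t\omega)>0$ for some $|t|\le m$.
\end{enumerate}
\end{Prop}

\begin{proof}
Put $\beta=4h$, $\Lambda=40nh$, and $r=9nm+\Lambda m/\beta$. Implied constants depend only on $n$ and $h$. Let $w(s)=m^{-2}\max(m-|s|,0)$, which has integral $1$. For a path $\omega$ define
\[
D_t(y)=\int w(s-t)\,d(\omega(s),y)\,ds .
\]
Differentiating in $t$, and using $\int w'=0$, gives
\[
|D_t(y)-d(\omega(t),y)|\le2nm,\qquad |\partial_tD_t(y)|\le4n,\qquad|\partial_t^2D_t(y)|\le4n/m .
\]
For a function $G\colon\Gamma\to[0,\Lambda m]$, to be chosen, set
\[
S_t(y)=G(y)-\beta D_t(y),\qquad M_t=\max_yS_t(y).
\]
Say that $y$ \textit{leads} if $S_t(y)\ge M_t-1/m$ for some $|t|\le2m$. Comparison with the point $\omega(t)$ shows that a leading point is within $7nm+(\Lambda m+1)/\beta\le r-n$ of $\omega(0)$. Define
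\begin{align*}
\psi_y(\omega)&=\max\bigl(0,\,1-m(M_0-S_0(y))\bigr),\\
\phi_y(\omega)&=\max_{s}\bigl(\psi_y(\sigma_s\omega)-|s|/m\bigr).
\end{align*}
The second maximum is attained with $|s|\le m$. Properties (1) and (2) follow. For (3) it suffices to find $G$ such that no path has $k=\lceil\epsilon m\rceil$ leading points. Suppose that $\omega$ has $k$ of them. We record this fact in a finite amount of data.

\textit{Step 1: few times suffice.} On $[-2m,2m]$ the functions $F_y(t)=S_t(y)+2\beta nt^2/m$ are convex, with slopes $O(1)$ and second derivatives $O(1/m)$. Their maximum $F$ is convex with slopes $O(1)$. So $q=O(m^{2/3})$ points $t_i$ cut $[-2m,2m]$ into intervals of length at most $m^{1/3}$, inside each of which $F'$ varies by at most $m^{-2/3}$.

On each of these intervals $M_t-S_t(y)=F(t)-F_y(t)$ is within $O(m^{-1/3})$ of an affine function. An affine function takes its minimum at an endpoint. Hence each leading $y$ satisfies $M_{t_i}-S_{t_i}(y)=O(m^{-1/3})$ for some $i$. This persists if we round the $t_i$ to $m^{-1}\ZZ$.

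Choose $\mu_i\in m^{-1}\ZZ$ within $1/m$ of $M_{t_i}$, so that $\mu_i=O(m)$. Put $b(y)=\min_i(\mu_i+\beta D_{t_i}(y))$. Then $G\le b+1/m$ everywhere, and $|G-b|=O(m^{-1/3})$ at the leading points.

\textit{Step 2: sampling the path.} For integers $-3m\le j<3m$ put $x_j=\omega(s_j)$, where the $s_j\in(j,j+1)$ are independent and uniformly distributed. Let
\[
D'_t(y)=\sum_jw_j(t)\,d(x_j,y),\qquad w_j(t)=\int_j^{j+1}w(s-t)\,ds\le 1/m.
\]
For $|t|\le2m$ we always have $|D'_t(y)-D_t(y)|\le n$. The expectation of $D'_t(y)$ is $D_t(y)+O(1/m)$, because $w$ varies by at most $m^{-2}$ on a unit interval.

Each of the $6m$ summands ranges over an interval of length at most $n/m$. By Hoeffding's inequality, $D'_t(y)$ deviates from its expectation by more than $m^{-1/3}$ with probability at most $2\exp(-m^{1/3}/(3n^2))$. So for large $m$ there is a sample with $|D'_{t_i}(y)-D_{t_i}(y)|=O(m^{-1/3})$ for all $i$ and all our $k$ leading points.

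A \textit{profile at $x$} is a function
\[
b'(y)=\min_{i\le q}\bigl(\mu_i+\beta D'_{t_i}(y)\bigr)
\]
formed from numbers $t_i$, $\mu_i$ in the finite sets above and from any sequence $(x_j)$ with $x_0=x$ and $d(x_j,x_{j+1})\le2n$. For large $m$ there are at most $e^{12nhm}m^{O(q)}\le e^{13nhm}$ profiles at $x$.

Put $c=\beta n+1$ and $\eta=m^{-1/4}$. Let $A_x$ be the following condition on $G$: for some profile $b'$ at $x$,
\begin{equation}\label{E:bad}
G<b'+c\ \text{ on } x[r],\qquad |G-b'|<\eta\ \text{ at $k$ points of } x[r].
\end{equation}
We have shown that a path with $k$ leading points forces $A_x$ for some $x$.

\textit{Step 3: the choice of $G$.} Let the $G(y)$ be independent exponential random variables of mean $1$. Put $z=e^{-c-1}/(2\eta)$, which exceeds $1$ for large $m$. For every real number $a$,
\[
z\,\mathbb{P}(|G(y)-a|<\eta)\le e^{-c-1}\min(1,e^{1-a})\le\mathbb{P}(G(y)\ge a+c).
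\]
So for a fixed profile the product
\[
\prod_{y\in x[r]}\bigl(\mathbf{1}_{G(y)<b'(y)+c}+z\,\mathbf{1}_{|G(y)-b'(y)|<\eta}\bigr)
\]
has expectation at most $1$. It is at least $z^k$ when \eqref{E:bad} holds. Since $z\to\infty$ with $m$, for large $m$ we get
\[
\mathbb{P}(A_x)\le e^{13nhm}z^{-\epsilon m}\le e^{-\Lambda m}.
\]

The event $B_x=A_x\cup\{G(x)>\Lambda m\}$ has probability at most $p=2e^{-40nhm}$. It is independent of the family of all $B_{x'}$ with $x'\notin x[2r]$, and $|x[2r]|\le N=e^{38nhm}$. For large $m$ we have $epN\le1$. Under this condition the Lov\'asz local lemma \cite[Chapter 5]{AS} says that any finite set of the $B_x$ can be avoided simultaneously. The conditions $A_x$ are open, so compactness of $[0,\Lambda m]^\Gamma$ gives a function $G$ which satisfies none of them.
\end{proof}

Let $\Prob(\Gamma)$ be the space of finitely supported probability measures on $\Gamma$ with the $\ell^1$ metric. The following is the main result of this section. It is essential that $\rho$ does not depend on $\delta$.

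\begin{Thm}\label{T:Two}
For every $n$ there is $\rho>0$ with the following property. For every $\delta>0$ there are functions $\theta\colon\Omega_n\to\RR$ and $f^+,f^-\colon\Omega_n\to\Prob(\Gamma)$ of finite range such that
\begin{enumerate}
\item $|\theta(\sigma_t\omega)-\theta(\omega)|\le|t|$;
\item $f^\pm(\omega)$ is supported in $\omega(0)[\rho]$;
\item $\|f^\pm(\sigma_t\omega)-f^\pm(\omega)\|\le\delta$ whenever $\pm\theta(\omega)\ge-n$ and $|t|\le n$.
\end{enumerate}
\end{Thm}

\begin{proof}
Apply Proposition \ref{P:Sparse} with $\epsilon=1/(1000n)$ and $m\ge64n$. Put $\rho=\max(2r,n(m+1))$ and choose $L\ge\max(m,16n/\delta)$. Let $\chi(a)=\min(4a,1)$, and define
\[
u_y(\omega)=\int_{-2L}^0\ \min_{s\le\tau\le0}\chi(\phi_y(\sigma_\tau\omega))\,ds .
\]
Along a fixed orbit we write $u_y(t)$ for $u_y(\sigma_t\omega)$, and similarly for other functions. On a time interval where $\phi_y\ge1/4$ we have $u_y(t)=\int_{t-2L}^t\kappa$. Here $\kappa\ge0$ is a fixed continuous nondecreasing function which equals $1$ on the interval. Hence on such an interval
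\begin{equation}\label{E:clock}
1-\frac{u_y(t)}{2L}\le u_y'(t)=1-\kappa(t-2L)\le1.
\end{equation}
Set
\begin{align*}
g_y&=\max\bigl\{\dist(u_y,\tfrac m4\ZZ),\ m(\tfrac12-\phi_y),\ u_y-L\bigr\},\\
\theta&=\min\bigl(8n,\ \min_yg_y\bigr)-4n .
\end{align*}
Along an orbit, $\min(8n,g_y)$ is locally $1$-Lipschitz where $\phi_y>1/4$ and is constant where $\phi_y<3/8$. This proves (1).

\textit{The function $\theta$ takes the value $4n$ in every time interval $J$ of length $m/8$.} Suppose $g_y<8n$ somewhere in $J$. Then $\phi_y\ge1/4$ and $u_y\le3L/2$ throughout $J$, so $1/4\le u_y'\le1$ there by \eqref{E:clock}. The values of $u_y$ on $J$ which are within $8n$ of $\frac m4\ZZ$ have measure at most $16n$. So the subset of $J$ where $g_y<8n$ has measure at most $64n$. At most $\epsilon m$ points $y$ contribute, and $64n\epsilon m<m/8$.

\textit{If $t_0<t_1\le t_0+L$ and $d(\omega(t_0),\omega(t_1))>2r$, then $\theta$ takes the value $-4n$ in $[t_0,t_1]$.} Choose $y$ with $\phi_y(t_1)=1$. Then $\phi_y(t_0)=0$, so $t_1-t_0\ge m$ and $u_y\le L$ on $[t_0,t_1]$. On $[t_1-m/2,t_1]$ we have $\phi_y\ge1/2$ and $u_y'\ge1/2$. So $u_y$ meets $\frac m4\ZZ$ there, and at that time $g_y=0$.

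It follows that $\omega$ has diameter at most $\rho$ on any interval of length at most $L$ on which $\theta$ omits one of the values $\pm4n$.

Fix a sign. Let $\lambda\colon\RR\to[0,1]$ be continuous, equal to $0$ below $-3n$ and to $1$ above $-2n$. Let $c_\omega(s)$ be the minimum of $\lambda(\pm\theta(\sigma_\tau\omega))$ over $\tau$ between $0$ and $s$. Writing $[x]$ for the point mass at $x$, put
\[
\nu(\omega)=\int_{-L}^Lc_\omega(s)\Bigl(1-\frac{|s|}L\Bigr)[\omega(s)]\,ds+(1-c_\omega(0))\int_0^1[\omega(s)]\,ds .
\]
This is a nonzero measure supported in $\omega(0)[\rho]$. Let $f^\pm=\nu/\|\nu\|$.

If $\pm\theta(\omega)\ge-n$ and $|t|\le n$, then $c_\omega=1$ on $[-n,n]$ and $c_{\sigma_t\omega}(s-t)=c_\omega(s)$. Since $c_\omega$ is nonincreasing in each direction away from $0$,
\[
\|\nu(\sigma_t\omega)-\nu(\omega)\|\le\frac nL\int_{-2L}^{2L}c_\omega\le\frac{4n}L\int_{-L/2}^{L/2}c_\omega\le\frac{8n}L\|\nu(\omega)\|.
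\]
So the normalized measures differ by at most $16n/L\le\delta$.
\end{proof}

\section{Bounded vanishing theorem}

Let $\cA$ be a small dg category over $\ZZ$ which is strictly closed under finite sums, shifts, and cones. We use the following properties of $\Knc$ on dg categories \cite{Sch,BGT}. It is Morita invariant, commutes with filtered colimits, takes Verdier sequences to cofiber sequences, and takes direct sums of functors to sums of maps.

Let $C$ be the wedge of the rays $\{y\}\times\NN$, $y\in\Gamma$, joined at $0$, with the path metric. Let $C^\infty$ be the space of sequences $u=(u_1,u_2,\dots)$ in $C$ with almost all terms $0$, with the sum metric.

\begin{Def}
A \textit{cellular module} $M$ has a set of \textit{cells} $e$. Each cell has a \textit{position} $(x_e,u_e)\in\Gamma\times C^\infty$, a \textit{height} in $\NN$, and an object $M_e$ of $\cA$. There must be numbers $p$ and $r$ such that, for all $e$, the terms of $u_e$ vanish beyond the $p$-th and lie on rays indexed by $x_e[r]$. In addition $M$ is a twisted complex: it has a column finite matrix $\partial$ of morphisms in $\cA$ satisfying the Maurer--Cartan equation. The nonzero entries of $\partial$ must preserve position and lower height.

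A morphism of degree $i$ is a column finite matrix of degree $i$ morphisms in $\cA$ whose nonzero entries change position by a bounded amount. With the usual differential for twisted complexes we get a dg category $\widehat\cO$. (We bound the number of cells by the continuum.) Let $\cO$ be the full subcategory of \textit{locally finite} modules, those with finitely many cells at each position.
\end{Def}

Each object of $\cO$ is isomorphic to a \textit{plain} one, with at most one cell at each position. We will see in section 5 that $\cO$ measures the failure of an assembly map to be an equivalence.

\begin{Thm}[Vanishing]\label{T:Van}
The spectrum $\Knc(\cO)$ is contractible.
\end{Thm}

The proof uses families of modules with additional control.

\begin{Def}
A \textit{control datum} consists of an index set with a filter, sets $W_i$ with maps $\pi\colon W_i\to\Gamma$, and a class of \textit{controlled} families $E=(E_i)$ of relations on the $W_i$. The class contains the diagonal and is closed under subrelations, inverses, finite unions, and composition. Membership in it depends only on the germ along the filter.

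An object of the dg category $\widehat\cD$ is a family of cellular modules $M_i$ in which each cell has a nonempty \textit{support} $|e|\subset W_i$. We require that $|e'|\subset|e|$ if $\partial$ has a nonzero entry from $e$ to $e'$. For each $i$ we also require that the sets $\pi|e|$ lie within a bounded distance of the points $x_e$.

A morphism is the germ of a family of morphisms for which there is a controlled $E$ with $|e'|\subset E_i[\,|e|\,]$ whenever the entry from $e$ to $e'$ is nonzero.

The full subcategory $\cD$ consists of the families of locally finite modules for which $(\bigcup_e|e|\times|e|)_i$ is controlled. Given subsets $U_i\subset W_i$, let $\cD_U\subset\cD$ consist of the objects whose supports lie in $E[U]$ for some controlled $E$.
\end{Def}

The next lemma adapts the usual argument with Karoubi filtrations \cite{CP}.

\begin{Lem}[Excision]\label{L:Exc}
If $W_i=U_i\cup V_i$, there is a homotopy pushout
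\[
\begin{CD}
\Knc(\cD_U\cap\cD_V)@>>>\Knc(\cD_U)\\
@VVV @VVV\\
\Knc(\cD_V)@>>>\Knc(\cD)
\end{CD}
\]
\end{Lem}

\begin{proof}
For $N$ in $\cD$, the cells with support in $E[V]$ form a subcomplex $N_E$ in $\cD_V$. Every morphism from an object of $\cD_V$ to $N$ factors through some $N_E$. So the dg module $\colim_E\cD(-,N_E)$ is built from $\cD_V$, and the cofiber of its map to $\cD(-,N)$ vanishes on $\cD_V$. The morphism complexes of the Verdier quotient $\cD/\cD_V$ are therefore
\begin{equation}\label{E:quot}
\cD(M,N)\big/\colim_E\cD(M,N_E).
\end{equation}
If $N$ is in $\cD_U$ then so is each $N_E$, and the same formula applies to $\cD_U/(\cD_U\cap\cD_V)$. So this quotient embeds fully faithfully in $\cD/\cD_V$. The embedding is essentially surjective, because $N/N_E$ lies in $\cD_U$ when $E$ is the diagonal.
\end{proof}

Let $Y$ be a simplicial complex with the $\ell^1$ metric, and let $\pi\colon Y\to\Gamma$ send simplices to sets of uniformly bounded diameter. Take $W_j=Y$ for $j\ge1$, with the cofinite filter. Call $E$ controlled if the supremum of the distances between $E_j$-related points tends to $0$. We write $\cP(Y)$ for the resulting category $\cD$, and use the same notation for subspaces of $Y$.

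\begin{Lem}\label{L:Poly}
If $Y$ is finite dimensional, then $\Knc\cP(Y)$ is contractible.
\end{Lem}

\begin{proof}
Suppose first that $\dim Y=0$. For large $j$, each support is a single vertex $v$ and morphisms preserve it. For a sequence $p=(p_j)$, let $\cP_p$ consist of the objects whose $j$-th term uses only the first $p_j$ coordinates of $C^\infty$. Define $\Phi\colon\cP_p\to\cP_{p+1}$ by taking a copy of each cell for every $k\ge0$ and setting its coordinate number $p_j+1$ equal to $(\pi(v),k)$. This is a functor because morphisms preserve $v$. Shifting $k$ gives an isomorphism $\mathrm{incl}\oplus\Phi\cong\Phi$, so the inclusion is zero on $K$-theory. As $\cP(Y)$ is the directed union of the $\cP_p$, its $K$-theory vanishes.

Next let $H_t$ be a uniformly continuous homotopy which changes $\pi$ by a bounded amount. Applying $H_t$ to supports gives functors. Put $\Psi(M)_j=\bigoplus_{0<i<j}H_{i/j}M_j$. Shifting the summands gives a controlled isomorphism $H_0\oplus\Psi\cong\Psi\oplus H_1$. Hence $H_0$ and $H_1$ agree on $K$-theory.

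Now let $\dim Y=q>0$. Let $V$ be the union of the $q$-simplices, each shrunk by the factor $1/2$ toward its barycenter, and let $U$ be the closure of the complement. Moving supports to nearest points identifies the three subcategories in Lemma \ref{L:Exc} with $\cP(U)$, $\cP(V)$, and $\cP(U\cap V)$. Uniformly continuous radial homotopies deform $U$ onto the $(q-1)$-skeleton and $V$ onto the barycenters. The space $U\cap V$ is uniformly homeomorphic to a disjoint union of boundaries of $q$-simplices. The lemma follows by induction on $q$.
\end{proof}

For each $n$ take $\rho$ from Theorem \ref{T:Two}. Let $Y_n$ be the complex of probability measures supported in some ball $x[\rho]$. Let $Y_n'$ be the complex of probability measures on $\Gamma\times\Gamma$ supported in some $x[\rho]\times x[\rho]$. Both are finite dimensional. Let $W_n$ be the set of triples $(\theta,w^+,w^-)$, where $\theta\in\RR$ and $w^+,w^-$ are probability measures supported in a common ball $x[\rho]$. In each case $\pi$ chooses such a center $x$.

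Consider the index set of pairs $(n,j)$, with $W_{n,j}=W_n$ and with germs taken as $n\to\infty$. Call $E$ controlled if the following two conditions hold.
\begin{enumerate}
\item There is $b$ such that $|\theta_1-\theta_2|\le b$ on $E_{n,j}$ for all large $n$ and all $j$.
\item For each sign and each $a$, for all sufficiently large $n$, the supremum of $\|w_1^\pm-w_2^\pm\|$ over the pairs in $E_{n,j}$ with $\pm\theta_1\ge-a$ tends to $0$ as $j\to\infty$.
\end{enumerate}
Replacing $a$ by $a+b$ shows that these families are closed under inverses and composition. Denote the resulting categories by $\cQ\subset\widehat\cQ$. Write $\rprod_n$ for $\colim_{n_0}\prod_{n\ge n_0}$.

\begin{Lem}\label{L:Null}
The map $\Knc(\cQ)\to\rprod_n\rprod_j\Knc(\cO)$ which forgets supports is null.
\end{Lem}

\begin{proof}
Apply Lemma \ref{L:Exc} to the subsets $\pm\theta\ge0$, with subcategories $\cQ_\pm$ and intersection $\cQ_0$. On an object of $\cQ_\pm$ the function $\pm\theta$ is bounded below. By condition (2), the projections to $w^+$, $w^+\otimes w^-$, and $w^-$ give a diagram
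\[
\begin{CD}
\Knc(\cQ_+)@<<<\Knc(\cQ_0)@>>>\Knc(\cQ_-)\\
@VVV @VVV @VVV\\
\rprod_n\Knc\cP(Y_n)@<<<\rprod_n\Knc\cP(Y_n')@>>>\rprod_n\Knc\cP(Y_n)
\end{CD}
\]
in which the lower maps take marginals. It comes from a strictly commutative diagram of functors, all compatible with forgetting supports. So the map in question factors through the homotopy pushout of the lower row. This pushout is contractible by Lemma \ref{L:Poly}.
\end{proof}

We now construct the transfer.

\begin{Def}
An \textit{$n$-move} from $x$ to $x'$ is a pair $(\ell,v)$ with $\ell\ge0$ and $v\in\Omega_n$, where $v=x$ on $(-\infty,0)$ and $v=x'$ on $[\ell-1,\infty)$. The $n$-moves form a space $\cM_n(x,x')$. The composite of $(\ell,v)$ and $(\ell',v')$ has length $\ell+\ell'$. Its path is $v(t)$ for $t<\ell$ and $v'(t-\ell)$ for $t\ge\ell$.
\end{Def}

The composite path is in $\Omega_n$, because $v$ is constant on $[\ell-1,\ell]$. Composition is strictly associative, and the constant moves of length $0$ are its identities. Let $C_*(x,x')$ be the union over $n$ of the singular chain complexes of $\cM_n(x,x')$.

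The augmentation $C_*(x,x')\to\ZZ$ is a chain homotopy equivalence. Indeed, in a compact family of $n$-moves we may first increase all lengths to a common $\ell\ge1$. We then deform $v(t)$ to $v(t/s)$ and let $s$ decrease to $0$. This contracts the family inside some $\cM_{n'}(x,x')$.

For plain modules we have $\cO(M,N)=\bigoplus_\gamma\cO_\gamma(M,N)$, where the entries of a matrix in $\cO_\gamma$ go from $x$ to $x\gamma$. Let $\cO^{\cM}$ be the dg category of plain modules with morphism complexes
\[
\bigoplus_{\gamma\in\Gamma}\cO_\gamma(M,N)\otimes C_*(1,\gamma).
\]
Composition uses left translation of moves and the shuffle product. The augmentation $\cO^{\cM}\to\cO$ is a quasi-equivalence.

\begin{Lem}[Transfer]\label{L:Tr}
The diagonal $\Knc(\cO)\to\rprod_n\rprod_j\Knc(\cO)$ factors through the map of Lemma \ref{L:Null}.
\end{Lem}

\begin{proof}
Fix $(n,j)$. Take $\theta$ and $f^\pm$ from Theorem \ref{T:Two} with $\delta=1/j$, and suppose they depend on $\omega|[-T,T]$. Let $V_x$ be the space of restrictions to $[-2T-1,0)$ of the paths in $\Omega_n$ which equal $x$ on $[-1,\infty)$. Define a continuous map
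\[
c\colon V_x\longrightarrow W_n,\qquad c(\omega)=(\theta,f^+,f^-)(\sigma_{-T-1}\omega).
\]
The set $\pi c(V_x)$ lies within a distance of $x$ that is bounded independently of $x$.

\textit{The action of moves.} Let $(\ell,v)$ be an $n$-move from $x$ to $x'$. Let $\widetilde\omega\in\Omega_n$ agree with $\omega$ at negative times and with $v$ at the others. Then $\omega\mapsto\sigma_\ell\widetilde\omega$ induces a map $V_x\to V_{x'}$, and these maps define a continuous, strictly associative action.

The value of $c$ before the move is $(\theta,f^+,f^-)(\sigma_{-T-1}\widetilde\omega)$. After the move it is $(\theta,f^+,f^-)(\sigma_\ell\sigma_{-T-1}\widetilde\omega)$. By Theorem \ref{T:Two}, the pairs of values arising in this way from moves of length at most $b$ form a controlled family. In condition (2) it suffices to take $n\ge\max(a,b)$.

\textit{The fibers.} The constant moves of lengths between $0$ and $2T+1$ contract $V_x$ to a point. The elements of $V_x$ take values in a fixed finite set and have at most $N$ jumps for some $N$. The conditions defining them are closed, so $V_x$ is compact.

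The moments $\int_{\omega=y}t^i\,dt$, for $y$ in this finite set and $i\le2N$, determine $\omega$. This is because the difference of two indicator functions $\mathbf 1_{\omega=y}$ changes sign at most $2N$ times. The moments are polynomials in the times of the jumps, so they identify $V_x$ with a compact semialgebraic set. Such a set has a finite triangulation \cite[Theorem 9.2.1]{BCR}. Choose one so fine that each coordinate of $c$ varies by at most $1/j$ on each simplex, and order its vertices.

\textit{The functor.} For a plain module $M$, let $\tr(M)_{n,j}$ be obtained by tensoring each $M_e$ with the singular chains of $V_{x_e}$. Its cells are the pairs $(e,s)$ with $s$ a singular simplex. Such a cell has the position of $e$, height $\dim s$, and support $c(\operatorname{im}s)$.

A morphism $g\otimes z$ of $\cO^{\cM}$ acts by $g$ on the first factor. On the second it acts by the translate $x_ez$, through the shuffle product and the action of moves. This is defined for all large $n$, and it is controlled because $z$ involves only moves of bounded length. We obtain a dg functor $\tr\colon\cO^{\cM}\to\widehat\cQ$.

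\textit{Finiteness.} Using simplicial instead of singular chains gives an object $\tr'(M)$ of $\cQ$ and an inclusion $\tr'(M)\to\tr(M)$. On each subcomplex of $V_x$, the inclusion of simplicial chains in singular chains has an acyclic cone. By the acyclic carrier theorem, the cone for $V_x$ has a contraction which carries each simplex $s$ into the smallest subcomplex containing its image. The fineness of the triangulation makes this contraction controlled. So $\tr(M)$ is homotopy equivalent in $\widehat\cQ$ to $\tr'(M)$, and $\tr$ induces a map
\[
\Knc(\cO)\simeq\Knc(\cO^{\cM})\longrightarrow\Knc(\cQ).
\]

Finally, forget the supports. The augmentations of the chains of the $V_x$ give maps $\tr(M)_{n,j}\to M$ which are natural with respect to $\cO^{\cM}\to\cO$. They are homotopy equivalences in $\widehat\cO$ because the $V_x$ are contractible. So the composite is the diagonal.
\end{proof}

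\begin{proof}[Proof of Theorem \ref{T:Van}]
The diagonal is injective on homotopy groups. It is null by Lemmas \ref{L:Null} and \ref{L:Tr}.
\end{proof}

\section{Descent and the Novikov conjecture}

We keep the dg category $\cA$ of section 4, with the trivial action. For a $\Gamma$-set $S$, the group acts on the product $\cA^S$ by permuting the factors.

\begin{Prop}\label{P:Coind}
If $\Gamma$ acts freely on $S$, then $\alpha(\cA^S)$ is an equivalence.
\end{Prop}

\begin{proof}
Replacing $\cA$ by $\cA^{S/\Gamma}$, we may assume that $S=\Gamma$. As a functor of $\cB$, the cofiber of $\alpha(\cB)$ commutes with filtered colimits and takes equivariant Verdier sequences to cofiber sequences. It vanishes on a direct sum $\bigoplus_\Gamma\cB'$ whose summands are permuted freely, since both sides of $\alpha$ are then $\Knc(\cB')$.

Let $\cB_p$ be the category of plain modules which use only the first $p$ coordinates of $C^\infty$, with those morphisms which preserve $x_e$. The group acts by $(x,u)\mapsto(x\gamma^{-1},u)$. Then $\cB_0\simeq\cA^\Gamma$, and the union $\cB_\infty$ satisfies $\cB_\infty\rtimes\Gamma\simeq\cO$.

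The swindle in Lemma \ref{L:Poly}, along the ray indexed by $x_e$, shows that $\cB_p\to\cB_{p+1}$ is zero on $K$-theory. So $\Knc(\cB_\infty)$ is contractible. By Theorem \ref{T:Van}, $\alpha(\cB_\infty)$ is an equivalence.

It remains to treat the quotients $\cB_p/\cB_{p-1}$. An object on which the coordinate $u_p$ is bounded is isomorphic to an object of $\cB_{p-1}$. As in \eqref{E:quot}, the quotient is obtained by discarding the morphisms whose images have bounded $u_p$. Modulo these, a morphism preserves both $x_e$ and the ray $y$ containing $u_p$. On each object $y^{-1}x_e$ takes finitely many values. So the quotient is the direct sum of the categories on which $y^{-1}x_e$ is constant, and $\Gamma$ permutes these freely and transitively. Hence all $\alpha(\cB_p)$ have the same cofiber as $\alpha(\cB_\infty)$.
\end{proof}

\begin{Thm}[Novikov conjecture in $G$-theory]\label{T:Main}
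Let $\Gamma$ be a finitely generated group with a finite dimensional classifying space, and let $R$ be left Noetherian. Then
\[
A_G\colon B\Gamma_+\wedge\Gnc(R)\longrightarrow\Gnc(R[\Gamma])
\]
is a split injection.
\end{Thm}

\begin{proof}
The group is torsion-free, so by Theorem \ref{T:Comp} it suffices to split $\alpha(\cA)$ for $\cA=\cA_R$. Model $E\Gamma$ by a semisimplicial set $Z$ of finite dimension $q$ with a free action. Below, homotopy limits are taken over the ordinals $[p]$, $p\le q$, and order preserving injections. They are finite limits, so they commute with homotopy orbits of spectra.

The diagonal functors and the projections give equivariant maps
\[
\Knc(\cA)\to\holim_p\Knc(\cA^{Z_p})\to\holim_p\prod_{Z_p}\Knc(\cA)\simeq\operatorname{Map}(|Z|_+,\Knc(\cA)).
\]
Their composite is an equivalence since $|Z|$ is contractible. So the left vertical map in the commutative square
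\[
\begin{CD}
\Knc(\cA)_{h\Gamma}@>{\alpha(\cA)}>>\Knc(\cA\rtimes\Gamma)\\
@VVV @VVV\\
\holim_p\Knc(\cA^{Z_p})_{h\Gamma}@>>>\holim_p\Knc(\cA^{Z_p}\rtimes\Gamma)
\end{CD}
\]
has a left inverse. The lower map is an equivalence by Proposition \ref{P:Coind}. Therefore $\alpha(\cA)$ has a left inverse.
\end{proof}

By Proposition \ref{P:Res}, strict modules are of type $\FP_\infty$. The next argument follows Kropholler's use of finite dimensional resolutions \cite{Kro}.

\begin{Cor}\label{C:FP}
Under the hypotheses of Theorem \ref{T:Main}, the inclusion of $\B(R[\Gamma])$ in the exact category of modules of type $\FP_\infty$ is an equivalence on $\Knc$. Hence assembly is a split injection for every exact subcategory of that category through which induction factors as an exact functor.
\end{Cor}

\begin{proof}
As in Theorem \ref{T:Comp}, both bounded derived categories embed in $D(R[\Gamma])$. We must show that a module $F$ of type $\FP_\infty$ lies in the thick subcategory generated by induced modules.

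With the diagonal action, $F\otimes_{\ZZ}C_*(Z)$ is a finite resolution of $F$ by modules of the form $R[\Gamma]\otimes_RN_p$. By choosing finitely generated submodules of the $N_p$ in decreasing order of $p$, we write it as a directed union of complexes of induced modules in degrees $0$ to $q$. Since $F$ is of type $\FP_\infty$, morphisms out of $F$ in the derived category commute with this union. So $F$ is a retract of one of the subcomplexes.
\end{proof}

This also covers the larger category of lean and insular modules from \cite{CG16} whenever its objects are of type $\FP_\infty$. We do not know whether that condition holds for all groups.

\begin{Rem}\label{R:Sharp}
L\"uck observed that assembly into the $K$-theory of all finitely generated modules need not be injective \cite[Remark 2.23]{Luc}. The same is true of modules of type $\FP_k$, for every finite $k$.

Let $\Gamma$ be the product of $k+1$ free groups of rank two. Let $N$ be the kernel of the map $\Gamma\to\ZZ$ which sends each standard generator to $1$. Then $N$ is of type $\FP_k$ \cite{Bie}, so $\ZZ[\Gamma/N]$ is a module of type $\FP_k$. The exact sequence
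\[
0\to\ZZ[\Gamma/N]\to\ZZ[\Gamma/N]\to\ZZ\to0
\]
shows that the trivial module has class $0$. A finite free resolution shows that its class is $\chi(\Gamma)\,[\ZZ[\Gamma]]=\pm[\ZZ[\Gamma]]$. So assembly kills the generator of $G_0(\ZZ)$, although $\Gamma$ has a finite classifying space.
\end{Rem}

\end{document}
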